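\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Pone}{\mathrm{P}^1}
\newcommand{\Ham}{\mathcal{H}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\g}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{Exact dimension and absolute continuity of the density of states}
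\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Anderson model on \(\Z\) with an arbitrary bounded single-site distribution, of entropy \(h\le\infty\), and with Lyapunov exponent \(\g(E)\). We prove that the density of states is absolutely continuous where \(\g<h\), and singular with local dimension \(h/\g\) where \(\g>h\). In particular, it is absolutely continuous for the Bernoulli potential \(\pm\la\) for every \(0<\la<1/2\).
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The density of states}

Let \(p\) be a compactly supported probability on \(\R\) which is not a point mass, and let \(\om=(v_n)_{n\in\Z}\) be independent with distribution \(p\). The Anderson model is the operator
\[(\Ham_\om u)(n)=u(n+1)+u(n-1)+v_nu(n)\]
on \(\ell^2(\Z)\). Its \emph{density of states} \(\N\) is the expectation of the spectral measure of the basis vector \(e_0\). It is a probability with support \([-2,2]+\supp p\). The solutions of \(\Ham_\om u=Eu\) are given by a random walk on \(\SL_2(\R)\), whose Lyapunov exponent \(\g(E)\) is positive and continuous in \(E\).

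Set \(h=-\sum_v p(\{v\})\log p(\{v\})\) if \(p\) is purely atomic, and \(h=\infty\) otherwise.

\begin{theorem}\label{main}
The restriction of \(\N\) to \(\{\g<h\}\) is absolutely continuous, and its restriction to \(\{\g>h\}\) is singular. For \(\N\)-a.e. \(E\),
\[\lim_{r\to0}\frac{\log\N(B(E,r))}{\log r}\;=\;\min\Big\{1,\frac{h}{\g(E)}\Big\}.\]
\end{theorem}

No arithmetic, genericity or smallness condition is imposed on \(p\). On the level set \(\{\g=h\}\) the theorem gives dimension one but does not decide absolute continuity.

\subsection{Absolute continuity}

The measure \(\N\) is known to be absolutely continuous when \(p\) has a bounded density (\cite{wegner}), and to be smooth under suitable regularity assumptions on \(p\) (\cite{simon-taylor}, \cite{campanino-klein}). For general \(p\), its distribution function is H\"older continuous (\cite{lepage}).

The test case has been the Bernoulli distribution, with mass \(1/2\) at each of \(\pm\la\). For large \(\la\) the measure \(\N\) is singular (\cite{ckm}, \cite{martinelli-micheli}), and the singular half of theorem \ref{main} is a version of the counting argument of \cite{ckm}. As \(\la\to0\), the H\"older exponent in the bulk of the spectrum tends to one (\cite{bourgain1}, \cite{hart-virag}). Bourgain \cite{bourgain2} obtained smoothness in the bulk for a special class of small algebraic numbers \(\la\), using expansion in groups. We know of no published result giving absolute continuity for a whole interval of values of \(\la\).

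\begin{corollary}\label{examples}
\begin{enumerate}
\item If \(p\) is not purely atomic, then \(\N\) is absolutely continuous.
\item The same holds if \(a:=\max_{v'\in\supp p}\int|v-v'|\,dp(v)<2(\cosh h-1)\). This covers every \(p\) at small enough coupling, and the Bernoulli distribution for \(0<\la<1/2\).
\item For the Bernoulli distribution with \(3/2<\la<\sqrt{15}/2\), the absolutely continuous part and the singular part of \(\N\) are both non-zero.
\end{enumerate}
\end{corollary}
\begin{proof}
In (1) we have \(h=\infty\). For (2), write \(E=2\cos\theta+v'\) with \(v'\in\supp p\). By variation of constants, a solution with fixed \(u(0),u(1)\) satisfies
\[|u(n)|\le Cn+\sum_{0<k<n}(n-k)\,|v_k-v'|\,|u(k)|.\]
Since \(u(k)\) is independent of \(v_k\), the sequence \(\E|u(n)|\) is bounded by a solution of \(y_{n+1}+y_{n-1}=(2+a)y_n\). Hence \(\cosh\g(E)\le1+a/2\). In the Bernoulli case \(a=\la\) and \(\cosh h=5/4\).

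For (3), at \(E=0\) we have \(\E u(n+1)^2=\la^2\E u(n)^2+\E u(n-1)^2\), so \(\g(0)<\log2\) when \(\la^2<15/4\). At \(E=2+\la\), the solution with \(u(0)=u(1)=1\) has \(u(n+1)/u(n)\ge E-v_n-1\), so \(\g(E)\ge\frac12\log(1+2\la)>\log2\). Both energies lie in \(\supp\N\).
\end{proof}

\subsection{Lyapunov dimension}

Ledrappier and Lessa \cite{ll} study the distribution of the Oseledets splitting of a random walk on \(\SL_d(\R)\). It is the product of two dynamical stationary measures. They prove exact dimensionality, bound the dimension in terms of entropy and exponents, and ask when the bound is attained. For the walk at energy \(E\), both factors have the same dimension \(\de(E)\), so the splitting has dimension \(\Delta(E)=2\de(E)\).

An eigenvalue is an energy at which the stable and unstable directions coincide. This suggests that \(\N\) should resemble a projection of the distribution of the splitting to a line, and we prove theorem \ref{main} in two corresponding steps.

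The first step is that the bound is attained: \(\de(E)=\min\{1,h/2\g(E)\}\) outside a set of energies of Hausdorff dimension zero. For finitely supported walks with exponential separation the dimension formula is due to Hochman and Solomyak \cite{hochman-solomyak}, and we follow the general scheme of \cite{hochman} and \cite{hochman-solomyak}. Exponential separation holds for algebraic data, but algebraic energies are \(\N\)-negligible. A degree bound as in \cite{kaloshin-rodnianski} only separates words of length \(n\) by \(e^{-Cn^2}\) at typical energies. We improve this to \(e^{-o(n^2)}\), and we prove an information inequality (proposition \ref{information}) for which that is enough. For self-similar measures, weak separation was exploited in \cite{breuillard-varju}, and the preprint \cite{openai} dispenses with separation; neither result is used here.

The second step is that \(\N\) is absolutely continuous where \(\Delta>1\). Between the scales \(r\) and nearly \(r^{3/2}\), we show that \(\N\) is a mixture of convolutions of two M\"obius images of the stationary measure at a frozen energy. These convolutions are regular as soon as \(\de>1/2\). In particular, \(\N\) is absolutely continuous in the range \(h/2<\g<h\), where the stationary measure itself is singular.

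Both steps rest on Li's spectral gap theorem \cite{li}, which allows us to average over a random dilation as in Marstrand's theorem. Averaging of this kind appears in \cite{nps} and \cite{hochman-shmerkin}. Projection theorems are a source of entropy growth in \cite{wu} and \cite{lpz}. The use of a convolution structure to pass from dimension to absolute continuity comes from \cite{shmerkin}.

\subsection{Organization of the paper}

Section \ref{results} states the intermediate theorems and the known results we use. The information inequality is proved in section \ref{translates} and the dimension formula in section \ref{dimension}. Section \ref{sums} treats convolutions at a fixed energy, and section \ref{perturbation} compares them with eigenvalues. We conclude in section \ref{final}.

\section{Statement of results}\label{results}

Let \(G=\SL_2(\R)\), \(\Omega=(\supp p)^\Z\) and \(\PP=p^\Z\). We write \(H\) for Shannon entropy and \(I\) for mutual information. The atom of a partition \(\cP\) containing \(x\) is \(\cP(x)\). The positive constants \(C,c\) may change from line to line.

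\subsection{Dynamical stationary measures}

We identify the projective line \(\Pone\) with \(\R\cup\{\infty\}\), so that \(G\) acts by M\"obius maps. Distances on \(\Pone\) are angles. In the expression \(\|gx\|\), the point \(x\in\Pone\) stands for a unit vector. The angular derivative of \(g\) at \(x\) is then \(\|gx\|^{-2}\).

For an energy \(E\in\R\), set
\[g_v=\begin{pmatrix}0&1\\-1&E-v\end{pmatrix},\qquad w_n=g_{v_1}\cdots g_{v_n},\qquad w_n^-=g_{v_{-1}}\cdots g_{v_{-n}}.\]
If \(\Ham_\om u=Eu\), then \(w_n\) maps \((u(n+1),u(n))\) to \((u(1),u(0))\), and \(w_n^-\) plays the same role on the left. For \(v\ne v'\) the matrices \(g_v^{-1}g_{v'}\) and \(g_vg_{v'}^{-1}\) are opposite unipotents, so the walk is Zariski dense.

Almost surely there are solutions \(u_\pm\), unique up to scalars, which decay at \(\pm\infty\). The variables
\[X=u_+(1)/u_+(0),\qquad X^-=u_-(-1)/u_-(0)\]
are independent. Their common distribution is the stationary measure \(\nu=\nu_E\). For each \(n\) we have \(X=w_nX'\), where \(X'\) has distribution \(\nu\) and is independent of \(v_1,\ldots,v_n\).

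Let \(\chi=2\g\), and let \(\kappa=I(v_1;X)\le h\) be the Furstenberg entropy. By the chain rule, \(I(w_n;X)=n\kappa\). By \cite[Theorem 2.7 and Lemma 2.5]{ll} (see also \cite{lessa}), \(\nu\) is exact dimensional with dimension
\begin{equation}\label{ly}\de=\kappa/\chi.\end{equation}
This does not require \(p\) to have countable support.

\subsection{Dimension and absolute continuity}

\begin{theorem}[Lyapunov dimension]\label{dimensiontheorem}
One has \(\de(E)=\min\{1,h/2\g(E)\}\) for all \(E\) outside a set of Hausdorff dimension zero.
\end{theorem}

\begin{theorem}[Absolute continuity]\label{actheorem}
The restriction of \(\N\) to \(\{\de>1/2\}\) is absolutely continuous.
\end{theorem}

\begin{theorem}[Local dimension]\label{localtheorem}
For \(\N\)-a.e. \(E\),
\[\min\{1,2\de(E)\}\le\liminf_{r\to0}\frac{\log\N(B(E,r))}{\log r}\le\limsup_{r\to0}\frac{\log\N(B(E,r))}{\log r}\le\frac{h}{\g(E)}.\]
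\end{theorem}

By H\"older continuity (\cite{lepage}), \(\N\) vanishes on sets of Hausdorff dimension zero. The upper local dimension of a measure on \(\R\) is almost everywhere at most one, and the measure is singular where it is less than one. So these three theorems imply theorem \ref{main}.

\subsection{Known results}\label{known}

The first three statements below hold for every compactly supported Zariski dense walk on \(G\). We use them for our walk and for its transpose. The constants depend on \(E\).

\subsubsection{Large deviations}
For each \(\e>0\) there are \(C,c\) such that for all \(n\) and all \(x\in\Pone\),
\begin{equation}\label{ldt}\PP\big(\big|\log\|w_nx\|-\g n\big|>\e n\big)\le Ce^{-cn},\end{equation}
and the same holds for \(\|w_n\|\) (Le Page, see \cite[Part A, Chapter V]{bougerol-lacroix}). Since \(\|w_n^{-1}X\|=\|w_nX'\|^{-1}\), with probability at least \(1-Ce^{-cn}\) we have
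\begin{equation}\label{typical}\|w_n\|\le e^{(\g+\e)n}\quad\text{and}\quad\|w_n^{-1}X\|\le e^{-(\g-\e)n}.\end{equation}

\subsubsection{Regularity}
There are \(C,c\) such that for all \(x\in\Pone\) and \(r>0\) (\cite{guivarch}),
\begin{equation}\label{regularity}\nu(B(x,r))\le Cr^c.\end{equation}

\subsubsection{Spectral gap}
The spectral gap theorem of \cite{li} bounds the iterates of the complex transfer operators in a H\"older norm. We need only the following consequence. There are \(b_0,C,c\) such that for real \(|b|\ge b_0\), Lipschitz \(f\), \(x\in\Pone\) and \(n\ge1\),
\begin{equation}\label{gap}\big|\E\,\|w_nx\|^{ib}f(w_nx)\big|\le C|b|^Ce^{-cn}\big(\|f\|_\infty+\mathrm{Lip}(f)\big).\end{equation}

\subsubsection{Localization}\label{localization}
For \(\PP\)-a.e. \(\om\), the operator \(\Ham_\om\) has pure point spectrum (\cite{ckm}). Moreover, for every eigenvalue \(E\) with eigenfunction \(\psi\), both \(\frac1n\log\|w_n\|\) and \(\frac1n\log\|w_n^-\|\) converge to \(\g(E)\), and \(|\psi(n)|\le e^{-\g(E)|n|+o(|n|)}\) (\cite{bucaj}; see also \cite{gorodetski-kleptsyn}).

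\section{Translates of the stationary measure}\label{translates}

The energy is fixed in this section. Fix also a real Schwartz function \(\vartheta\) on \(\R\) whose Fourier transform equals \(1\) on \([-1,1]\) and vanishes outside \([-2,2]\). Put \(\vartheta_r(x)=r^{-1}\vartheta(x/r)\).

\subsection{Random dilations}

\begin{lemma}[Averaging over the dilation]\label{dilation}
There are \(c_0\in(0,1)\) and \(C\) such that for every \(m\ge1\), every \(x\in\Pone\) and every \(e^{c_0m}\)-Lipschitz function \(F:\R\times\Pone\to[0,1]\),
\[\E\,F(\log\|w_mx\|,w_mx)\le C\sup_{y\in\Pone}\int_\R F(\sigma,y)\,d\sigma+Ce^{-c_0m}.\]
The same holds for the transpose of \(w_m\).
\end{lemma}
\begin{proof}
After multiplying by a cutoff we may assume that \(F\) is supported in \(|\sigma|\le Cm\). Convolution in \(\sigma\) with \(\vartheta_r\), where \(r=e^{-2c_0m}\), changes \(F\) uniformly by \(O(e^{-c_0m})\). The expectation of the convolved function is
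\[\frac1{2\pi}\int\widehat\vartheta(rb)\,\E\big[\|w_mx\|^{ib}\,\widehat F(b,w_mx)\big]\,db,\]
where \(\widehat F\) is the Fourier transform in \(\sigma\). The range \(|b|\le b_0\) contributes at most \(C\sup_y\int F(\sigma,y)\,d\sigma\). The Lipschitz norm of \(\widehat F(b,\cdot)\) is at most \(Cme^{c_0m}\). So by (\ref{gap}) the remaining range contributes at most \(Cr^{-C}me^{c_0m}e^{-cm}\), which is \(O(e^{-c_0m})\) if \(c_0\) is small.
\end{proof}

\subsection{Sparseness at every scale}

For \(t\ge0\), let \(\D_t\) be the partition of \(\Pone\) into \(2^{\lceil t/\log2\rceil}\) equal arcs, chosen so that these partitions are nested.

\begin{lemma}\label{sparse}
Let \(\de<\de'<1\). There are \(p_0>0\) and \(C_1\ge2\) with the following property. For all large \(\ell\) and all \(t\ge C_1\ell\), there is a union \(S\) of arcs of \(\D_{t+\ell}\), with at most \(e^{\de'\ell}\) of them in each arc of \(\D_t\), such that \(\nu(S)\ge p_0\).
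\end{lemma}
\begin{proof}
Let \(m=\lceil\ell/\chi\rceil\) and write \(X=w_mX'\). Then
\[H(\D_{t+\ell}(X))\le I(w_m;X)+H(\D_t(X'))+H\big(\D_{t+\ell}(X)\,|\,w_m,\D_t(X')\big).\]
The logarithm of the derivative of \(w_m\) is \(e^{Cm}\)-Lipschitz. So if \(C_1\) is large, the arc \(w_m\D_t(X')\) has length at most \(Ce^{-t}\|w_mX'\|^{-2}\). The last entropy is therefore at most \(C+\E(\ell-2\log\|w_mX'\|)^+=o(\ell)\). By (\ref{ly}),
\[H\big(\D_{t+\ell}(X)\,|\,\D_t(X)\big)\le m\kappa+o(\ell)=\de\ell+o(\ell),\]
uniformly in \(t\). Let \(S\) be the union of the arcs of \(\D_{t+\ell}\) whose conditional measure in their arc of \(\D_t\) is at least \(e^{-\de'\ell}\). Markov's inequality gives \(\nu(S)\ge1-\de/\de'-o(1)\).
\end{proof}

\subsection{An information inequality}

Let \(U\subset G\) be a small cube around the identity in exponential coordinates, with the Euclidean distance. Let \(\Q_t\), for \(t\ge0\), be its dyadic partition into \(8^{\lceil t/\log2\rceil}\) cubes.

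\begin{proposition}\label{information}
Assume \(\de<1\). There are \(C,c\) such that for every random element \(q\) of \(U\) independent of \(X\), and every \(L\ge1\),
\[I(q;qX)\ge c\,H(\Q_L(q))-C\sqrt L.\]
\end{proposition}
\begin{proof}
We may assume that \(L\) is large. Fix \(\de'\in(\de,1)\) and put
\[m=\lceil\sqrt L\rceil,\qquad\ell=c_0m/2,\qquad s=(1-\de')\ell/7.\]
Write \(X=wX'\) with \(w=w_m\), where \(q,w,X'\) are independent, and set \(Y=qX\). The function \(J(t)=I(\Q_t(q);Y\,|\,w)\) is non-negative and non-decreasing, and
\[J(t)\le I((q,w);Y)=I(q;Y)+m\kappa.\]
We claim that if \(C_2\) is a large constant, then for all \(t\ge C_2m\),
\begin{equation}\label{window}J(t+\ell)-J(t)\ge c\,H\big(\Q_{t+s}(q)\,|\,\Q_t(q)\big)-C.\end{equation}
Sum this over the \(O(\sqrt L)\) values \(t=C_2m+js<L\), \(j\ge0\). The left sides add up to at most \(\lceil\ell/s\rceil\sup J\), and \(H(\Q_{C_2m}(q))=O(m)\). So the claim implies the proposition.

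To prove it, condition on the cube \(\Q_t(q)\) and let \(\theta\) be the conditional distribution of \(q\). For \(q'\) in this cube, let \(\bar q'\) be the center of \(\Q_{t+\ell}(q')\). Since \(w\) is independent of \(q\), we must bound \(I(\bar q;(w,Y))\) from below.

\emph{A test.} Put \(t'=t-\chi m\) and \(r=e^{-t'-\ell+2s}\). Let \(S\) be given by lemma \ref{sparse} for \(t'\) and \(\ell\). Say that \(q'\) is \emph{accepted} if \(w^{-1}(\bar q')^{-1}Y\) is within \(r\) of \(S\). This depends only on \(\bar q'\) and \((w,Y)\).

Write \((\bar q')^{-1}q=\exp(\rho Z)\) with \(\|Z\|=1\). Then \(\rho\) is comparable to \(|q-\bar q'|\), so \(\rho\le Ce^{-t}\). We view \(Z\) as a vector field on \(\Pone\). In the angular coordinate it is a combination of \(1,\cos2x,\sin2x\) whose coefficient vector has norm comparable to one. In this coordinate, Taylor's formula gives
\begin{equation}\label{taylor}w^{-1}(\bar q')^{-1}Y=X'+\rho\,Z(wX')\,\|wX'\|^2+O(e^{Cm}\rho^2).\end{equation}
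The error is at most \(r/2\) if \(C_2\) is large. The event
\[\Gamma=\big\{X'\in S,\ \big|2\log\|wX'\|-\chi m\big|\le s\big\}\]
is independent of \(q\) and has probability at least \(p_0/2\). On \(\Gamma\) the element \(q'=q\) is accepted, because in that case \(\rho\le Ce^{-t-\ell}\).

\emph{Distant elements are rarely accepted.} Fix \(q,q'\) with \(|q-q'|\ge e^{-t-s}\), so that \(\rho\ge ce^{-t-s}\). We show that
\begin{equation}\label{false}\PP(\Gamma\text{ holds and }q'\text{ is accepted})\le Ce^{-c_1s}\end{equation}
for a constant \(c_1\in(0,1)\). The set \(\{|Z|<e^{-s}\}\) is covered by two arcs of length \(Ce^{-s/2}\). By (\ref{regularity}), it contains \(wX'\) with probability at most \(Ce^{-cs}\).

For the rest, condition on \(X'=x\) and consider
\[F(\sigma,y)=F_1(\sigma)\,F_2(y)\,F_3\big(x+\rho Z(y)e^{2\sigma}\big),\]
where the \(F_i\) are Lipschitz cutoffs with values in \([0,1]\) such that:
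\begin{itemize}
\item \(F_1=1\) if \(|2\sigma-\chi m|\le s\), and \(F_1=0\) if \(|2\sigma-\chi m|\ge s+1\);
\item \(F_2=1\) if \(|Z|\ge e^{-s}\), and \(F_2=0\) if \(|Z|\le e^{-s}/2\);
\item \(F_3=1\) within \(2r\) of \(S\), and \(F_3=0\) at distance more than \(3r\) from \(S\).
\end{itemize}
They can be chosen so that \(F\) is \(Ce^\ell\)-Lipschitz, and \(Ce^\ell\le e^{c_0m}\).

Fix \(y\) with \(F_2(y)>0\). On the support of \(F_1\), the map \(\sigma\mapsto x+\rho Z(y)e^{2\sigma}\) is monotone with speed at least \(ce^{-t'-3s}\), and it stays within \(Ce^{-t'+s}\) of \(x\). In that arc the support of \(F_3\) has length at most \(Ce^se^{\de'\ell}r\). Hence
\[\int F(\sigma,y)\,d\sigma\le Ce^{6s-(1-\de')\ell}=Ce^{-s}.\]
Now (\ref{false}) follows from (\ref{taylor}) and lemma \ref{dilation}.

\emph{Conclusion.} Given \(\Gamma\) and \((w,Y)\), the conditional distribution of \(\bar q\) is carried by the accepted set \(A\). Its relative entropy with respect to the distribution of \(\bar q\) is therefore at least \(-\log\theta(A)\). By Jensen's inequality given \(q\), and (\ref{false}),
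\[I(\bar q;(w,Y)\,|\,\Gamma)\ge-\E\log\big(\theta(B(q,e^{-t-s}))+Ce^{-c_1s}\big).\]
Let \(\pi(q)=\theta(\Q_{t+s}(q))\). Each cube of \(\Q_{t+s}\) is within \(e^{-t-s}\) of boundedly many others, so \(\E[\theta(B(q,e^{-t-s}))/\pi(q)]\le C\). By Jensen's inequality again, the right side above is at least \(\E\min\{-\log\pi(q),c_1s\}-C\).

At most \(Ce^{3s}\) cubes of \(\Q_{t+s}\) have positive measure, so \(\E(-\log\pi(q)-3s)^+\le C\). It follows that
\[I(\bar q;(w,Y)\,|\,\Gamma)\ge\tfrac{c_1}{3}\,\E(-\log\pi(q))-C.\]
Finally, \(I(\bar q;(w,Y))\ge\PP(\Gamma)\,I(\bar q;(w,Y)\,|\,\Gamma)-\log2\). Averaging over the cube \(\Q_t(q)\) gives (\ref{window}).
\end{proof}

\section{Proof of theorem \ref{dimensiontheorem}}\label{dimension}

\subsection{The coarse position of the walk}

Give \(G\) a left-invariant Riemannian metric. Let \(\cP\) be a Voronoi partition of a maximal separated set, with separation so small that the cell of each center \(a\) lies in \(aU\).

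\begin{lemma}\label{coarse}
For each \(E\), one has \(H(\cP(w_n))=n\kappa+o(n)\) and \(I(w_n;X\,|\,\cP(w_n))=o(n)\).
\end{lemma}
\begin{proof}
Both \(\cP(w_n)\) and \(\D_{\chi n}(X)\) take at most \(e^{Cn}\) values. We show that on the event (\ref{typical}), each determines the other up to \(Ce^{4\e n}\) choices.

If \(w_n\in aU\), then \(\|a^{-1}X\|\le Ce^{-(\g-\e)n}\). Since
\begin{equation}\label{sine}\sin\angle(x,x')\le\|a^{-1}x\|\,\|a^{-1}x'\|,\end{equation}
this confines \(X\) to a set of diameter \(Ce^{-(\chi-2\e)n}\).

Conversely, let \(x\) be an endpoint of \(\D_{\chi n}(X)\). Then \(\cP(w_n)\) lies in the set of \(g\) with \(\|g\|\le Ce^{(\g+\e)n}\) and \(\|g^{-1}x\|\le Ce^{-(\g-\e)n}\). Rotate \(x\) to \(\infty\). The point \(z=g(i)\) of the upper half-plane then satisfies \(\operatorname{Im}z\ge ce^{(\chi-2\e)n}\) and \(|z|\le Ce^{(\chi+2\e)n}\). This region has hyperbolic area at most \(Ce^{4\e n}\), which bounds the number of cells.

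Hence the entropy of either variable given the other is \(o(n)\). By exact dimensionality and (\ref{ly}), \(H(\D_{\chi n}(X))=n\kappa+o(n)\). This gives the first assertion, and also \(I(\cP(w_n);X)\ge n\kappa-o(n)\). The second assertion follows since \(I(w_n;X)=n\kappa\).
\end{proof}

\subsection{Separation of words}

\begin{lemma}[Subquadratic separation]\label{separation}
Given \(\eta,K>0\), there is a sequence \(L_n=o(n^2)\) with the following property. Let \(w,w'\) be the matrices \(w_n\) of two words in \((\supp p)^n\) whose first distinct letters differ by at least \(\eta\). Then the upper right entry of \(w^{-1}w'\) has modulus at least \(e^{-L_n}\), for all \(E\) outside \(2n\) intervals of length \(2e^{-Kn}\).
\end{lemma}
\begin{proof}
Cancel the common prefix. We are left with words \(v,v'\) of length \(k\le n\) with \(|v_1-v_1'|\ge\eta\). Let \(T\) be the restriction of the operator with potential \(v\) to \(\{1,\ldots,k\}\). At the complex energy \(z\), the second column \((b,d)\) of \(w\) satisfies
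\[d=\det(z-T),\qquad b/d=\langle e_1,(z-T)^{-1}e_1\rangle.\]
The entry in question is \(P=db'-bd'=dd'f\), where \(f=b'/d'-b/d\). Uniformly in the words,
\[|f(z)|\le2/|\operatorname{Im}z|,\qquad f(z)=(v_1'-v_1)z^{-2}+O(|z|^{-3})\quad\text{as }z\to\infty.\]
So \(P\) has degree \(2k-2\), its leading coefficient has modulus at least \(\eta\), and its zeros lie in a fixed disc \(|z|\le R\). Taking \(R\ge3\) large, we also have \(|f(\pm4iR)|\ge c\).

For \(0<y\le2R\), apply the Poisson inequality to \(\log|f|\) on \(\{\operatorname{Im}z\ge y\}\), at the point \(4iR\). Together with the upper bound for \(|f|\), it gives
\[\int_{-2R}^{2R}\big|\log|f(x+iy)|\big|\,dx\le C(1+|\log y|).\]
The same holds in the lower half-plane, so the integral of \(\big|\log|f|\big|\) over \(|z|\le2R\) is bounded. Let \(\tau<1\) and let \(E\) be real with \(|E|\le R+1\). Pairing \(\log|f|\) with the Laplacian of a bump function gives, with multiplicities,
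\[\#\{\text{zeros of }P\text{ in }B(E,\tau)\}\le\#\{\text{zeros of }dd'\text{ in }B(E,2\tau)\}+C\tau^{-2}.\]

To bound the right side we use a finite volume form of the estimate of \cite{craig-simon}. Fix \(j\ge2\) and cut \(\{1,\ldots,k\}\) into \(\lceil k/j\rceil\) blocks of length at most \(j\). Suppose that \(T\) has more than \(2\lceil k/j\rceil\) eigenvalues in \(B(E,2\tau)\). Then some unit vector \(u\) in the span of their eigenvectors vanishes at the first two sites of each block. Solving the recurrence in each block gives \(1\le C^j\|(T-E)u\|\le2\tau C^j\), which is false for a small enough \(\tau=\tau(j)\).

So for this \(\tau\) and every real \(E\), the polynomial \(P\) has at most \(4n/j+C(j)\) zeros in \(B(E,\tau)\). If \(E\) is at distance at least \(e^{-Kn}\) from all zeros, then
\[|P(E)|\ge\eta\,\tau^{2n}\exp\big(-Kn(4n/j+C(j))\big).\]
Since \(j\) is arbitrary, the lemma follows.
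\end{proof}

\subsection{End of the proof}

Fix \(h'<h\). We first find \(\eta>0\) and a random \(\eta\)-separated set \(A_1\subset\supp p\) containing \(v_1\), such that \(H(v_1|A_1)\ge h'\).

If \(p\) is purely atomic, fix a large finite set of atoms. Let \(A_1\) be this set when it contains \(v_1\), and \(A_1=\{v_1\}\) otherwise. If \(p\) has a continuous part of mass \(a>0\), then for any \(M\) it dominates the sum of \(M\) measures of mass \(a/3M\) with disjoint compact supports. With probability \(a/3\), let \(A_1\) consist of one sample from each of them, and let \(v_1\) be uniform in \(A_1\). Otherwise draw \(v_1\) from the remainder of \(p\) and put \(A_1=\{v_1\}\). Then \(H(v_1|A_1)=\frac a3\log M\), which is as large as we like.

Take independent copies \((v_i,A_i)\), write \(\mathbf A=(A_1,\ldots,A_n)\), and let \(M\) bound the cardinality of the \(A_i\). Let \(\la\) be any probability on \(\R\) with \(\la(B(E,r))\le Cr^\beta\) for some \(\beta>0\). Apply lemma \ref{separation} with \(K\) large. Call \((E,\mathbf A)\) \emph{bad} if its lower bound fails for some pair of distinct words in \(A_1\times\cdots\times A_n\). For each \(\mathbf A\), the bad energies have \(\la\)-measure at most \(CnM^{2n}e^{-\beta Kn}\le Ce^{-n}\). By Fubini's theorem, for \(\la\)-a.e. \(E\) the probability that \((E,\mathbf A)\) is bad tends to zero.

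Fix such an \(E\) and suppose that \(\de(E)<1\). Write \(w_n=a_nq_n\), where \(a_n\) is the center of \(\cP(w_n)\) and \(q_n\in U\). Put \(L=L_n+C\) with \(C\) large. Apply proposition \ref{information} conditionally on \((a_n,\mathbf A)\). Since \(X\) and \(\mathbf A\) are independent given \(w_n\), lemma \ref{coarse} gives
\[c\,H(\Q_L(q_n)\,|\,a_n,\mathbf A)\le I(w_n;X\,|\,a_n,\mathbf A)+C\sqrt L\le I(w_n;X\,|\,a_n)+C\sqrt L=o(n).\]
Unless \((E,\mathbf A)\) is bad, \(\mathbf A\), \(a_n\) and \(\Q_L(q_n)\) determine the word. Hence
\[nh'\le H(v_1,\ldots,v_n\,|\,\mathbf A)\le H(a_n)+o(n)=n\kappa+o(n).\]

Let \(h'\) increase to \(h\) along a sequence. For \(\la\)-a.e. \(E\), either \(\de=1\) or \(\kappa=h\). By (\ref{ly}) and \(\kappa\le h\), in both cases \(\de=\min\{1,h/\chi\}\). The exceptional set is Borel and is null for every such \(\la\). By Frostman's lemma it has Hausdorff dimension zero. \qed

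\section{Sums of independent directions}\label{sums}

The energy is again fixed.

\subsection{Large deviations for the local dimension}

The next lemma corresponds to the continuity of the \(L^q\)-dimension as \(q\downarrow1\), proved for self-similar measures in \cite{shmerkin-solomyak}.

\begin{lemma}\label{frostman}
For each \(\e>0\) there are \(C,c\) such that for all \(0<r<1\),
\[\nu\{x:\nu(B(x,r))>r^{\de-\e}\}\le Cr^c.\]
\end{lemma}
\begin{proof}
For a probability \(\la\) on \(\Pone\), consider the Poisson integral \(P_\la(g)=\int\|g^{-1}x\|^{-2}d\la(x)\). We have \(|\log P_\la(g)|\le2\log\|g\|\). Also \(P_\la(gg')=P_\la(g)P_{\la'}(g')\), where the probability \(\la'\) depends only on \(\la\) and \(g\).

Let \(\e>0\) be small. Combine exact dimensionality with the weak type inequality for the maximal function \(\sup_r\la(B(x,r))/\nu(B(x,r))\). This gives \(K\), independent of \(\la\), such that with probability at least \(1-\e\) we have \(\la(B(X,r))\le Kr^{\de-\e}\) for all \(r\). When (\ref{typical}) holds at time \(m\), (\ref{sine}) gives
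\[\|w_m^{-1}x\|\ge e^{(\g-\e)m}\max\{e^{-\chi m},\sin\angle(x,X)\}.\]
If both events occur, then \(P_\la(w_m)\le CKe^{((1-\de+\e)\chi+2\e)m}\). In all cases \(P_\la(w_m)\le e^{Cm}\). So there are \(C_3\), independent of \(\e\), and \(m=m(\e)\) such that for every \(\la\),
\[\E\log P_\la(w_m)\le((1-\de)\chi+C_3\e)m.\]

The increments of \(j\mapsto\log P_\nu(w_{jm})\) are therefore bounded, and their conditional expectations obey this bound. By Azuma's inequality,
\[P_\nu(w_n)\le e^{((1-\de)\chi+2C_3\e)n}\]
outside an event of probability \(Ce^{-cn}\). Under (\ref{typical}) we have \(\|w_n^{-1}x\|\le2e^{-(\g-\e)n}\) on \(B(X,e^{-\chi n})\). Thus, with probability at least \(1-Ce^{-cn}\),
\[\nu(B(X,e^{-\chi n}))\le4e^{-(\chi-2\e)n}P_\nu(w_n)\le4e^{-(\de\chi-(2C_3+2)\e)n}.\]
Since \(\e\) is arbitrary, the lemma follows.
\end{proof}

\subsection{Convolutions}

For \(g\in G\), let \(t(g)\) be the inverse of the squared norm of its bottom row. By the Iwasawa decomposition, \(g\) acts on \(\R\cup\{\infty\}\) by
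\[gx=b(g)+t(g)\,k_yx,\]
where \(y\in\Pone\) is the direction of the bottom row and \(k_y\) is the rotation with bottom row \(y\).

\begin{proposition}\label{convolution}
There is \(\tau>0\) such that for every \(\e>0\) there are \(C,c\) with the following property. Let \(m\ge1\), \(\rho>0\) and \(g_1,g_2\in G\) satisfy
\[e^{-\e m}\le t(g_i)e^{-\chi m}/\rho\le e^{\e m}\qquad(i=1,2).\]
Let \(\zeta\) be the distribution of \(g_1X_1+g_2X_2\), where \(X_1,X_2\) are independent with distribution \(\nu\). Let \(1\le R\le R'\le e^{\tau m}\).
\begin{enumerate}
\item If \(\de>1/2\), then
\[\|\zeta*(\vartheta_{\rho/R}-\vartheta_{\rho/R'})\|_1\le Ce^{-cm}+Ce^{4\e m}R^{1/2-\de}.\]
\item Let \(\de\le1/2\). Let \(S\subset\R\) be closed, and suppose that its intersection with each interval of length \(\rho\) is covered by \(M\) intervals of length \(\rho/R\). Then
\[\zeta(S)\le Ce^{-cm}+Ce^{4\e m}M^{1/2}R^{-\de}.\]
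\end{enumerate}
\end{proposition}
\begin{proof}
Take \(\tau=c_0/3\). The assertions are trivial if \(\e\ge\tau/2\) or if \(m\) is bounded, so assume otherwise. Put \(D=e^{\e m/3}\). We will use the standard relation, valid for finite measures \(\la\) on \(\R\),
\begin{equation}\label{plancherel}\frac1R\int_{-R}^R|\widehat\la(\xi)|^2d\xi\;\asymp\;\sum_{j\in\Z}\la\big([j/R,(j+1)/R)\big)^2.\end{equation}

\emph{One factor.} Apply lemma \ref{frostman}, with \(\e/3\), at the radii \(e^{-j}\) for \(\e m/3\le j\le m\). We obtain a restriction \(\nu_0\) of \(\nu\), of mass at least \(1-Ce^{-cm}\), such that \(\nu_0(J)\le CD|J|^\de\) for all arcs with \(|J|\ge e^{-m}\).

For \(y\in\Pone\), let \(\la^y\) be the measure \((k_y)_*\nu_0\) on \(\R\), multiplied by a fixed \(1\)-Lipschitz cutoff equal to \(1\) on \([-D,D]\) and supported in \([-2D,2D]\). By (\ref{regularity}), its mass is at least \(1-Ce^{-cm}\). It satisfies \(\la^y(J)\le CD|J|^\de\) for intervals with \(|J|\ge e^{-m}\).

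Fix \(g\in G\), whose bottom row has direction \(y_0\), and write \(X=wX'\) with \(w=w_m\). Put \(y=w^{\mathsf T}y_0\) and \(\sigma=\log\|w^{\mathsf T}y_0\|\). Then
\[gX=b(gw)+t(g)e^{-\chi m}\cdot e^{\chi m-2\sigma}k_yX'.\]
Let \(\la_w\) be the dilation of \(\la^y\) by \(e^{\chi m-2\sigma}\) if this factor lies in \([D^{-1},D]\), and let \(\la_w=0\) otherwise. By (\ref{ldt}), up to a measure of mass \(Ce^{-cm}\), the distribution of \(gX\) is the average of the images of \(\la_w\) under \(x\mapsto b(gw)+t(g)e^{-\chi m}x\).

Let \(1\le|\xi|\le2e^{(\tau+\e)m}\). Then \(|\widehat\la_w(\xi)|^2\le F(\sigma,y)\), where
\[F(\sigma,y)=F_1(\chi m-2\sigma)\,\big|\widehat{\la^y}(e^{\chi m-2\sigma}\xi)\big|^2\]
and \(F_1\) is a \(1\)-Lipschitz cutoff, equal to \(1\) on \([-\log D,\log D]\) and supported within distance \(1\) of that interval. The Lipschitz constant of \(F\) is at most \(CD^3|\xi|\le e^{c_0m}\). By (\ref{plancherel}),
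\[\int F(\sigma,y)\,d\sigma\le\frac{CD}{|\xi|}\int_{|u|\le3D|\xi|}|\widehat{\la^y}(u)|^2du\le CD^3|\xi|^{-\de}.\]
So lemma \ref{dilation} gives
\[\E|\widehat\la_w(\xi)|^2\le Ce^{\e m}(1+|\xi|)^{-\de}\qquad\text{for }|\xi|\le2e^{(\tau+\e)m}.\]

\emph{Two factors.} Apply this to \(g_1\) and \(g_2\) independently. Up to a measure of mass \(Ce^{-cm}\), \(\zeta\) is the average of the images of a random measure \(\la\) under random maps \(x\mapsto b+\rho x\). Here \(\la\) has mass at most one, is supported in \(|x|\le4e^{2\e m}\), and satisfies
\[\E|\widehat\la(\xi)|^2\le Ce^{4\e m}(1+|\xi|)^{-2\de}\qquad\text{for }|\xi|\le2e^{\tau m}.\]

For (1), the Fourier transform of \(f=\la*(\vartheta_{1/R}-\vartheta_{1/R'})\) is supported in \(R\le|\xi|\le2R'\). Hence \(\E\|f\|_2^2\le Ce^{4\e m}R^{1-2\de}\). On \(|x|\le5e^{2\e m}\) we apply the Cauchy--Schwarz inequality. The integral of \(|f|\) over the complement is at most \(C/R\), by the decay of \(\vartheta\).

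For (2), the preimage of \(S\) meets the support of \(\la\) in at most \(CMe^{2\e m}\) of the intervals in (\ref{plancherel}). The expectation of the sum in (\ref{plancherel}) is at most \(Cme^{4\e m}R^{-2\de}\). The Cauchy--Schwarz inequality gives the result.
\end{proof}

\section{Perturbation of eigenvalues}\label{perturbation}

Let \(\psi\) be a real unit eigenfunction of \(\Ham_{\om_*}\), with eigenvalue \(E_*\) and \(\psi(0)\ne0\). Let \(\varphi\) be the solution of the same equation with \(\varphi(0)=0\) and \(\varphi(1)=1/\psi(0)\). For \(0<\e<\g_0/100\), we say that \(\psi\) is \emph{\((\g_0,\e,K)\)-regular} if
\[|\psi(0)|\ge1/K,\qquad|\psi(k)|\le Ke^{-(\g_0-\e)|k|},\qquad|\varphi(k)|\le Ke^{(\g_0+\e)|k|}\qquad(k\in\Z).\]

Now let \(\om\) agree with \(\om_*\) on \([-n,n]\), and let its other coordinates be independent with distribution \(p\). Compute \(X\) and \(X^-\) for \(\om\) at the energy \(E_*\), and set
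\begin{equation}\label{model}\tE=E_*+\psi(0)^2(X+X^-)-\psi(0)\big(\psi(1)+\psi(-1)\big).\end{equation}

\begin{lemma}[Approximate eigenvalues]\label{quasimode}
Assume that \(\psi\) is \((\g_0,\e,K)\)-regular.
\begin{enumerate}
\item Up to an additive constant, \(\tE=g_1X_1+g_2X_2\), where \(X_1,X_2\) are independent with distribution \(\nu_{E_*}\), and the non-random \(g_i\in G\) satisfy \(|\log t(g_i)+2\g_0n|\le2\e n+C\).
\item With probability at least \(1-Ce^{-cn}\), we have \(|\tE-E_*|\le Ce^{-(2\g_0-3\e)n}\), and there is \(\Phi\in\ell^2(\Z)\) with
\[\|\Phi-\psi\|\le Ce^{-cn},\qquad\|(\Ham_\om-\tE)\Phi\|\le Ce^{-(3\g_0-7\e)n}.\]
\end{enumerate}
The constants depend only on \(p,\g_0,\e,K\), on a lower bound for \(\g(E_*)\), and on the constants in (\ref{ldt}) and (\ref{regularity}) at \(E_*\).
\end{lemma}
\begin{proof}
Write \(W(f,f')=f(n)f'(n+1)-f(n+1)f'(n)\) and \(|f|_n=(f(n)^2+f(n+1)^2)^{1/2}\). Since \(W(\psi,\varphi)=1\), we have \(|\varphi|_n\ge1/|\psi|_n\). Every solution \(u\) on \([0,n+1]\) satisfies \(u(0)=\psi(0)W(u,\varphi)\), so the bottom row of \(w_n\) has norm \(|\psi(0)||\varphi|_n\). Hence the M\"obius map \(g_1:x\mapsto\psi(0)^2w_nx\) has \(t(g_1)=|\varphi|_n^{-2}\). The left half-line is symmetric, and (1) follows.

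For (2), let \(u\) be the solution on \([0,\infty)\), for \(\om\) at the energy \(E_*\), which decays at \(+\infty\) and has \(u(0)=\psi(0)\). The direction of \((u(n+1),u(n))\) has distribution \(\nu_{E_*}\). By (\ref{regularity}), with probability at least \(1-Ce^{-cn}\) it makes an angle at least \(e^{-\e n}\) with \((\varphi(n+1),\varphi(n))\). Since \(W(u,\varphi)=1\), this gives \(|u|_n\le Ce^{-(\g_0-2\e)n}\).

Let \(\e'>0\) be small compared with \(\e\). By (\ref{typical}), with probability at least \(1-Ce^{-cn}\) we have \(|u|_{n+j}\le e^{-\g(E_*)j/2}|u|_n\) for all \(j\ge\e'n\). For smaller \(j\) we use \(|u|_{n+j}\le e^{Cj}|u|_n\). So the norm of \(u\) on \([n,\infty)\) is at most \(Ce^{\e n}|u|_n\).

On \([0,n+1]\) we have \(u=\psi+W(\psi,u)\varphi\), and \(|W(\psi,u)|\le Ce^{-(2\g_0-3\e)n}\). Make the same construction on the left, and join the two pieces at \(0\). We obtain \(u\in\ell^2(\Z)\) with
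\[\|u-\psi\|\le Ce^{-(\g_0-4\e)n},\qquad(\Ham_\om-E_*)u=ae_0,\qquad|a|\le Ce^{-(2\g_0-3\e)n},\]
where \(a=u(1)+u(-1)-\psi(1)-\psi(-1)\). Notice that \(\tE=E_*+a\psi(0)\).

It remains to correct \(u\) to first order. The vector \(f=e_0-\psi(0)\psi\) is orthogonal to \(\psi\). Define
\begin{gather*}
A(0)=0,\qquad A(k+1)-A(k)=-\varphi(k)f(k),\\
B(k)=\sum_{j<k}\psi(j)f(j)=-\sum_{j\ge k}\psi(j)f(j).
\end{gather*}
By variation of constants, \(\eta=A\psi+B\varphi\) solves \((\Ham_{\om_*}-E_*)\eta=f\). We have \(|A(k)|\le Ce^{2\e|k|}\) and \(|B(k)|\le Ce^{-2(\g_0-\e)|k|}\), so \(|\eta(k)|\le Ce^{-(\g_0-3\e)|k|}\). For \(\Phi=u-a\eta\) we compute
\[(\Ham_\om-\tE)\Phi=a\psi(0)(\psi-u)-a(\Ham_\om-\Ham_{\om_*})\eta+a^2\psi(0)\eta.\]
The operator \(\Ham_\om-\Ham_{\om_*}\) is a bounded potential vanishing on \([-n,n]\). So each term has norm at most \(Ce^{-(3\g_0-7\e)n}\).
\end{proof}

\section{Proof of theorems \ref{actheorem} and \ref{localtheorem}}\label{final}

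\subsection{Uniform blocks}

Enumerate measurably the eigenvalues of \(\Ham_\om\) whose eigenfunction does not vanish at \(0\). By section \ref{localization}, a Borel set is \(\N\)-null if and only if each of these eigenvalues belongs to it with probability zero. It therefore suffices to consider one of them, say \(\bE(\om)\), with its unit eigenfunction \(\psi_\om\) normalized by \(\psi_\om(0)>0\).

For \(\theta>0\), let \(\Sigma_\theta\) be the set of energies with \(\g\ge2\theta\) at which proposition \ref{convolution} holds with \(\tau=2\theta\). These sets increase to \(\R\) as \(\theta\downarrow0\). Let \(0<\e<\theta/100\). A \emph{\((\theta,\e)\)-block} is a compact set \(B\subset\Omega\) on which \(\bE\) and \(\psi_\om\) are continuous, and for which there are \(\g_0\ge\theta\) and \(K,C,c\) such that for all \(\om,\om'\in B\):
\begin{enumerate}
\item \(\psi_\om\) is \((\g_0,\e,K)\)-regular, \(|\g(\bE(\om))-\g_0|\le\e\), and \(\|\psi_\om-\psi_{\om'}\|\le1/10\);
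\item lemma \ref{quasimode} holds for \(\psi_\om\) with the constants \(C,c\);
\item proposition \ref{convolution} holds at the energy \(\bE(\om)\), with \(\tau=2\theta\), with \(30\e\) in place of \(\e\), and with the constants \(C,c\).
\end{enumerate}
For prescribed constants, the set of energies at which (\ref{ldt}), (\ref{regularity}) or proposition \ref{convolution} holds is coanalytic, hence universally measurable. By section \ref{localization}, the separability of \(\ell^2(\Z)\) and Lusin's theorem, every measurable subset of \(\{\bE\in\Sigma_\theta\}\) is, up to a null set, a countable union of \((\theta,\e)\)-blocks. In particular, we need no uniformity in \(E\) in the results of section \ref{known}.

Fix a block \(B\). Let \(B_m\) be the set of \(\om\) which agree on \([-10m,10m]\) with some \(\om_*\in B\). By compactness, the sets \(B_m\) decrease to \(B\), and \(\om_*\) can be chosen as a Borel function of \(\om|_{[-10m,10m]}\). Define \(\tE_m\) on \(B_m\) by (\ref{model}), with \(n=10m\), \(E_*=\bE(\om_*)\) and \(\psi=\psi_{\om_*}\).

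For any vectors \(\Phi,\Phi'\) and real numbers \(E,E'\),
\[|E-E'|\,|\langle\Phi,\Phi'\rangle|\le\|(\Ham_\om-E)\Phi\|\,\|\Phi'\|+\|(\Ham_\om-E')\Phi'\|\,\|\Phi\|.\]
For large \(m\), property (1) shows that the vectors given by lemma \ref{quasimode} at the steps \(m\) and \(m+1\) have inner product at least \(1/2\) with each other, and with \(\psi_\om\) if \(\om\in B\). Hence, outside an event of probability \(Ce^{-cm}\),
\begin{equation}\label{coupling}
|\tE_m-\tE_{m+1}|\le Ce^{-29\g_0m}\text{ on }B_{m+1},\qquad|\tE_m-\bE|\le Ce^{-29\g_0m}\text{ on }B.
\end{equation}

Set
\[\rho_m=e^{-22\g_0m},\qquad R_m=e^{\theta m},\qquad r_m=\rho_m/R_m\ge e^{-23\g_0m}.\]
Condition on \(\om|_{[-10m,10m]}\), with \(m\) large. By part (1) of lemma \ref{quasimode}, the distribution of \(\tE_m\) is a translate of a measure \(\zeta\) as in proposition \ref{convolution}, with \(\rho=\rho_m\) and with \(30\e\) in place of \(\e\).

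\subsection{Proof of theorem \ref{actheorem}}

Fix \(\theta>0\) and \(\de_0\in(1/2,1)\), and take \(\e\) with \(120\e<\theta(\de_0-1/2)\). It suffices to show that the image of \(\PP|_B\) under \(\bE\) is absolutely continuous, for each \((\theta,\e)\)-block \(B\) on which \(\de(\bE)\ge\de_0\).

Let \(\zeta_m\) be the image of \(\PP|_{B_m}\) under \(\tE_m\), and let \(f_m=\zeta_m*\vartheta_{r_m}\). For large \(m\) we have \(\rho_m/r_{m+1}\le e^{2\theta m}\). Averaging part (1) of proposition \ref{convolution} over the conditioning gives
\[\|\zeta_m*(\vartheta_{r_m}-\vartheta_{r_{m+1}})\|_1\le Ce^{-cm}+Ce^{120\e m}e^{-\theta(\de_0-1/2)m}.\]
Since \(\|\vartheta_r(\cdot-x)-\vartheta_r\|_1\le C|x|/r\), the first estimate in (\ref{coupling}) gives
\[\|(\zeta_m-\zeta_{m+1})*\vartheta_{r_{m+1}}\|_1\le C\,\PP(B_m\setminus B_{m+1})+Ce^{-cm}+Ce^{-6\g_0m}.\]
Both bounds are summable in \(m\), so \(f_m\) converges in \(L^1(\R)\). By the second estimate in (\ref{coupling}), and since \(\PP(B_m\setminus B)\to0\), the \(f_m\) converge as distributions to the image of \(\PP|_B\) under \(\bE\). This measure therefore has a density. \qed

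\subsection{Proof of the lower bound in theorem \ref{localtheorem}}

On \(\{\de>1/2\}\) the bound follows from theorem \ref{actheorem} and Lebesgue's differentiation theorem. For the other energies, fix \(\theta>0\) and \(0<\alpha<2\de_0\le1\), and take \(\e\) with \(120\e<\theta(\de_0-\alpha/2)\). Let \(B\) be a \((\theta,\e)\)-block on which \(\de_0\le\de(\bE)\le1/2\).

Let \(i(t,E)\) be minus the logarithm of the \(\N\)-measure of the dyadic interval of length \(2^{-\lceil t/\log2\rceil}\) containing \(E\). Put \(t_m=22\g_0m\) and
\[S_m=\{E:\ i(t_m+\theta m,E)<i(t_m,E)+\alpha\theta m\}.\]
Each dyadic interval of depth \(t_m\) contains at most \(R_m^\alpha\) intervals of depth \(t_m+\theta m\) belonging to \(S_m\). So the closed \(r_m\)-neighborhood of \(S_m\) satisfies the hypothesis of part (2) of proposition \ref{convolution}, with \(R=R_m\) and \(M=CR_m^\alpha\). With (\ref{coupling}), we obtain
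\[\PP(B\cap\{\bE\in S_m\})\le Ce^{-cm}+Ce^{120\e m}e^{-\theta(\de_0-\alpha/2)m}.\]
By the Borel--Cantelli lemma, almost surely on \(B\) we have \(\bE\notin S_m\) for all large \(m\).

Let \(m_1=1\), and let \(m_{j+1}\) be the least integer with \(t_{m_{j+1}}\ge t_{m_j}+\theta m_j\). The intervals \([t_{m_j},t_{m_j}+\theta m_j)\) are disjoint, their lengths tend to infinity, and the gaps between them are bounded. Since \(i\) is non-decreasing in \(t\), summing its increments gives \(\liminf_ji(t_{m_j},\bE)/t_{m_j}\ge\alpha\). Therefore
\[\liminf_{t\to\infty}\frac{i(t,\bE)}{t}\ge\frac{\alpha}{1+\theta/(22\g_0)}\quad\text{almost surely on }B.\]
Here \(\g_0\ge\g(\bE)/2\). Let \(\alpha,\de_0,\theta\) range over rational values, with \(\theta\to0\). We get \(\liminf i(t,E)/t\ge2\de(E)\) for \(\N\)-a.e. \(E\) with \(\de(E)\le1/2\). Local dimensions defined by dyadic intervals and by balls agree almost everywhere, so the lower bound follows. \qed

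\subsection{Proof of the upper bound in theorem \ref{localtheorem}}

We may assume that \(h<\infty\). For almost every \(\om_*\), the law of large numbers shows that the set of \(\om\) agreeing with \(\om_*\) on \([-n,n]\) has probability \(e^{-2nh+o(n)}\). Put \(E_*=\bE(\om_*)\) and \(\g_0=\g(E_*)\). For each small \(\e\), the eigenfunction \(\psi=\psi_{\om_*}\) is \((\g_0,\e,K)\)-regular for some \(K\).

Let \(\Pi\) be the spectral projection of \(\Ham_\om\) on \(J_n=B(E_*,e^{-(2\g_0-4\e)n})\). On the event in part (2) of lemma \ref{quasimode}, we have \(\|(\Ham_\om-E_*)\Phi\|\le Ce^{-(2\g_0-3\e)n}\), and so \(\|\Phi-\Pi\Phi\|\le Ce^{-\e n}\). For large \(n\) this gives
\[\|\Pi e_0\|\ge|\langle e_0,\Pi\Phi\rangle|/\|\Phi\|\ge|\psi(0)|/2.\]
Hence \(\N(J_n)=\E\|\Pi e_0\|^2\ge e^{-2nh+o(n)}\). The upper local dimension of \(\N\) at \(E_*\) is thus at most \(h/(\g_0-2\e)\). Letting \(\e\to0\) completes the proof. \qed

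\end{document}
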